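\documentclass[12pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{mathptmx}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Sur}{\mathcal{S}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\RR}{\mathsf{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\step}[1]{\par\smallskip\noindent\underline{\textit{Step #1}}\ }

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

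\begin{document}

\title{A Hopf-Lax formula for the number of colorings\\ of a sparse random graph}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the exponential growth rate of the number of proper $q$-colorings of an Erd\H{o}s-R\'enyi graph, for every large $q$ and every average degree below the colorability threshold. This includes the condensed phase, where replica symmetry fails. The limit is the one predicted by one-step replica symmetry breaking. It is expressed through the Hopf-Lax formula for a Hamilton-Jacobi equation on a space of measures, of the kind introduced by Dominguez and Mourrat for inference on sparse graphs. The proof places a Gibbs measure on clusters of colorings, and shows that this measure is replica symmetric by a contraction argument. For every $q\geq 3$, we also relate the number of colorings to the zero-temperature limit of the Potts antiferromagnet.
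\end{abstract}

\section{Introduction and main results}

Dominguez and Mourrat \cite{DM1} introduced a class of Hamilton-Jacobi equations on spaces of measures, proved a Hopf-Lax formula for those with a convex non-linearity, and suggested that such equations should describe other sparse mean-field systems. In \cite{DM2}, this formula gives the mutual information of the disassortative stochastic block model. Computing this mutual information amounts to evaluating a log-likelihood ratio when the graph is drawn from the block model, and in that situation Bayes' rule enforces replica symmetry. When the graph is instead drawn from the Erd\H{o}s-R\'enyi model, the same quantity is the free energy of a diluted spin glass, and replica symmetry can break. We solve this second problem for the block model with many communities and no edges inside communities. Up to normalization, the likelihood ratio of this model is the number of proper colorings of the graph.

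Fix $q\geq 3$, write $[q]=\{1,\ldots,q\}$, and denote by $Z(G)$ the number of proper $q$-colorings of a graph $G$. Let $d_q$ be the supremum of those $d$ for which the random graph $G(n,d/n)$ is $q$-colorable with high probability. By \cite[Theorem 1.2]{CKPZ} and \cite{BCHRV}, there is a \emph{condensation threshold}
\begin{equation}\label{e.cond}
d_{q,\mathrm{cond}}=(2q-1)\log q-2\log 2+o(1) \qquad (q\to\infty)
\end{equation}
such that, for $d<d_{q,\mathrm{cond}}$,
\begin{equation}\label{e.RS}
\frac1n\log Z\big(G(n,d/n)\big)\to \Sigma(d):=\log q+\frac d2\log\Big(1-\frac1q\Big) \quad\text{in probability},
\end{equation}
while for $d>d_{q,\mathrm{cond}}$ the number of colorings is exponentially smaller than \eqref{e.RS} would indicate. Its growth rate for $d_{q,\mathrm{cond}}<d<d_q$ was predicted in \cite{KMRSZ, ZK} by the cavity method of \cite{MP}. We now describe this prediction.

Let $\X$ be the simplex of probability vectors on $[q]$, with vertices $e_1,\ldots,e_q$. A \emph{survey} is a probability measure on $\X$ that is invariant under permutations of the colors, and $\Sur$ denotes the set of surveys. Given $\mu_1,\ldots,\mu_D\in\X$, we set
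\begin{equation}
w_c=\prod_{i\leq D}\big(1-\mu_i(c)\big) \quad\text{and}\quad w=\sum_{c\in[q]}w_c.
\end{equation}
For $x\in(0,1]$ and probability measures $P_1,\ldots,P_D$ on $\X$, we define the measure
\begin{equation}\label{e.M}
\M_x(P_1,\ldots,P_D)=\int w^x\,\delta_{(w_1/w,\ldots,w_q/w)}\ud P_1(\mu_1)\cdots\mathrm{d} P_D(\mu_D)
\end{equation}
on $\X$, and we write $W_x(P_1,\ldots,P_D)$ for its total mass. The kernel and the initial condition of our problem are
\begin{equation}
g_x(P,P')=\log\int(1-\mu\cdot\mu')^x\ud P(\mu)\ud P'(\mu') \quad\text{and}\quad \psi_x(\lambda)=\E\log W_x(\Pi_\lambda),
\end{equation}
where $P,P'\in\Sur$, and $\Pi_\lambda$ is a Poisson process on $\Sur$ with finite intensity $\lambda$. For surveys we have $\log(1-1/q)\leq g_x\leq 0$, and
\begin{equation}\label{e.addpoint}
\log W_x(P_1,\ldots,P_D,P)=\log W_x(P_1,\ldots,P_D)+g_x(\M_x/W_x,P).
\end{equation}
The Gateaux derivative of $\psi_x$ is therefore of the form $\int g_x(P',\cdot)\ud\nu(P')$ for a probability measure $\nu$. This is the structure considered in \cite{DM1}, with $\Sur$ in place of $[-1,1]$, and the corresponding equation is
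\begin{equation}\label{e.HJ}
\partial_tf=\mathsf C_x(D_\lambda f),\qquad f(0,\cdot)=\psi_x,\qquad \mathsf C_x\Big(\int g_x(P',\cdot)\ud\nu(P')\Big)=\frac12\iint g_x\ud\nu\ud\nu.
\end{equation}
Here the kernel is non-positive definite, so the Hopf-Lax formula is an infimum. At $\lambda=0$ it reads
\begin{equation}\label{e.HL}
f_x(t)=\inf_{\nu\in\Pr(\Sur)}\PP_x(t,\nu),\qquad \PP_x(t,\nu)=\psi_x(t\nu)-\frac t2\iint g_x\ud\nu\ud\nu.
\end{equation}
We take \eqref{e.HL} as a definition, and no well-posedness theory for \eqref{e.HJ} will be needed. By \eqref{e.addpoint}, the functional $\PP_x$ is $1$-Lipschitz in $t$, and $\PP_1(t,\nu)=\Sigma(t)$ for every $\nu$. Our main result is the following.

\begin{theorem}\label{t.main}
There exists $q_0$ such that for every $q\geq q_0$ and every $0<d<d_q$,
\begin{equation}\label{e.main}
\frac1n\log Z\big(G(n,d/n)\big)\to s(d):=\inf_{0<x\leq1}\frac{f_x(d)}{x}\quad\text{in probability}.
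\end{equation}
\end{theorem}

The formula can be evaluated to leading order in $q$. In particular, the condensed phase is an interval whose length tends to $2\log2-1$.

\begin{corollary}\label{c.explicit}
As $q$ tends to infinity, $d_q=(2q-1)\log q-1+o(1)$. For every fixed $1<\kappa<2\log2$,
\begin{equation}
s\big((2q-1)\log q-\kappa\big)=\frac{1+o(1)}{2q}\min_{0<x\leq1}\frac{\kappa-2+2^x}{x}.
\end{equation}
\end{corollary}

One ingredient of the proof holds for every number of colors. Let $G_n(t)$ be the multigraph on $[n]$ with an independent Poisson$(t/n)$ number of edges between any two distinct vertices. Let $Z_\beta(G)$ be the sum over all $\sigma\in[q]^n$ of $e^{-\beta H(\sigma)}$, where $H(\sigma)$ is the number of monochromatic edges. By \cite[Theorem 2]{BGT}, the inner limit in
\begin{equation}
\Phi(t)=\lim_{\beta\to\infty}\lim_{n\to\infty}\frac1n\E\log Z_\beta\big(G_n(t)\big)\in[-\infty,\log q]
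\end{equation}
exists. That result is stated for a fixed number of edges, which makes no difference since each edge changes $\log Z_\beta$ by at most $\beta$. The function $\Phi$ is non-increasing.

\begin{theorem}\label{t.zero}
Let $q\geq3$. If $0<d<t$ and $s<\Phi(t)$, then $Z(G(n,d/n))\geq e^{ns}$ with high probability. Consequently, $n^{-1}\log Z(G(n,d/n))$ converges in probability to $\Phi(d)$ at every $d$ where $\Phi$ is right-continuous.
\end{theorem}

In particular, $\Phi(d)=-\infty$ for $d>d_q$, and then with high probability there is no coloring to count. Theorem \ref{t.main} therefore leaves out only the single degree $d=d_q$.

The bound $\Phi\leq s$ comes from interpolation, and the difficulty lies in the converse. Near $d_q$, the colorings form well-separated clusters $\CC$, and we study the Gibbs measure that gives weight $|\CC|^x$ to each cluster. As long as no cluster dominates, two sampled clusters are nearly orthogonal. We show that the cavity equations are a contraction in this region, so that $f_x$ is a lower bound for the free energy of the clusters. We then increase $x$ until a cluster dominates, and its size gives the lower bound in \eqref{e.main}. Two observations make this possible. First, the posterior weight of a given coloring increases when edges compatible with it are added. By the Harris inequality, the frozen structure of the planted model is thus inherited by our measure. Second, we tilt the law of the graph by a small power of the partition function, which removes all integrability problems caused by the hard constraints.

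We now discuss earlier work. Following \cite{AN}, the second moment method was pushed to the condensation threshold in \cite{COV}, from which we borrow the definition of a cluster. The upper bound on $d_q$ in Corollary \ref{c.explicit} is due to \cite{CO}. The interpolation bounds of \cite{FL, PT} were developed for colorings in \cite{ACG}. The closest analogue of Theorem \ref{t.main} is the computation by Sly, Sun and Zhang \cite{SSZ} of the number of solutions of random regular NAE-SAT. It also uses the weights $|\CC|^x$, but relies on a second moment argument, for two spin values and on graphs whose local structure is deterministic. Fluctuating neighborhoods are the main obstacle in the determination of the $k$-SAT threshold in \cite{DSS}, and the cavity approach absorbs them at no cost. Panchenko has recently proved M\'ezard-Parisi formulas for $k$-SAT and for diluted Potts models \cite{Pan1,Pan2}. Formulas of this type optimize over hierarchies of arbitrary depth, whereas Theorem \ref{t.main} asserts that a single level is exact. We make no such claim for small $q$, and our $q_0$ is very large.

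Several of our tools are taken from elsewhere. Combining a decomposition into clusters with the cavity method goes back to Talagrand's work on the $p$-spin model \cite{Tal}. We use the scheme of Aizenman, Sims and Starr \cite{ASS}, the pinning lemma of \cite{Mon, CKPZ}, cores as in \cite{ACO, Mol}, and greedy colorings as in \cite{AM}. The first step of Lemma \ref{l.replace} adapts the replacement of short clauses that Carenini used to prove the satisfiability conjecture \cite{Car}; see \cite[Section 6.1]{Pan3}, where it is applied to the zero-temperature limit of $k$-SAT. The second step passes to a spread subfamily as in \cite{ALWZ}.

The paper is organized as follows. Theorem \ref{t.zero} is proved in Section \ref{s.zero}. In Section \ref{s.clusters} we construct the Gibbs measure on clusters and show that most vertices are frozen. Section \ref{s.cavity} sets up the cavity method, and Section \ref{s.RS} contains the contraction argument. Theorem \ref{t.main} and Corollary \ref{c.explicit} are deduced in Section \ref{s.HL}. The first moment estimates and the interpolation bound are given in Appendices \ref{a.first} and \ref{a.interp}.

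\section{From positive to zero temperature}\label{s.zero}

In this section, we prove Theorem \ref{t.zero}. At low temperature, there are many proper colorings once a small set of vertices is deleted. We will halve this set repeatedly, at a small cost in the average degree. We first record a consequence of $Z\leq Z_\beta$ and of Azuma's inequality, applied conditionally on the number of edges. If $s_0>\Phi(t)$, then there is $\rho>0$ such that
\begin{equation}\label{e.conc}
\P\big\{Z(G_n(t'))>e^{ns_0}\big\}\leq e^{-\rho n}
\end{equation}
for all $t'$ close to $t$ and all large $n$.

Let $\Gamma_s$ be a collection of Poisson$(s)$ independent uniform elements of $[n]^2$. For $V\subset[n]$ and $\TT\subset[q]^V$, write $\TT[\Gamma_s]$ for the set of $\sigma\in\TT$ with $\sigma_u\neq\sigma_v$ for all $(u,v)\in\Gamma_s\cap V^2$. For $J\subset[n]$, write $\TT_J$ for the set of $\sigma\in\TT$ that do not use the color $1$ on $J\cap V$.

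\begin{lemma}\label{l.replace}
Let $T$ be large enough in terms of $q$, and let $N>0$. Suppose that $\TT$ is invariant under permutations of the colors, and that $\P\{|\TT[\Gamma_T]|\geq N\}\geq3/4$. If $J$ consists of $D$ independent uniform vertices, then
\begin{equation}
\P\big\{|\TT_J|<Ne^{-\sqrt T}\big\}\leq\big(32D^2/\sqrt T\big)^q.
\end{equation}
\end{lemma}

\begin{proof}
Call $J$ \emph{blocking} if $|\TT_J|<Ne^{-\sqrt T}$, and let $r=\lfloor\sqrt T/4\rfloor$. We may assume that $0<32D^2<\sqrt T$.

\step{1: replacing edges by vertices.}
We claim that for any $\TT'\subset[q]^V$, any $N',y>0$ and a uniform vertex $v$,
\begin{equation}\label{e.hybrid}
\P\big\{|\TT'_{\{v\}}|\geq N'/2\big\}\geq\P\big\{|\TT'[\Gamma_y]|\geq N'\big\}-4/y.
\end{equation}
We may assume that $|\TT'|\geq N'$. Let $b$ be the proportion of vertices with $|\TT'_{\{v\}}|<N'/2$. An edge between two of these leaves fewer than $N'$ colorings, so the probability on the right is at most $e^{-yb^2}\leq(1+yb^2)^{-1}$. This is at most $1-b+4/y$, as one sees in each of the cases $b\leq4/y$, $4/y<b\leq1/2$ and $b>1/2$.

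Now fix $J_0$ with $|J_0|<q$. Every coloring misses a color on $J_0$, so $|\TT_{J_0}[\Gamma_T]|\geq|\TT[\Gamma_T]|/q$ by symmetry. Split $\Gamma_T$ into $r$ independent copies of $\Gamma_{T/r}$, and apply \eqref{e.hybrid} to each in turn, conditionally on all other constraints. Since $4r^2/T\leq1/4$ and $2^{-r}/q\geq e^{-\sqrt T}$, the union of $J_0$ with $r$ uniform vertices is blocking with probability at most $1/2$.

\step{2: amplification.}
Let $r'=\lfloor r/D\rfloor$ and $K=r'/(2D)\geq\sqrt T/(32D^2)$. For $I\subset[D]$ and $v_I\in[n]^I$, let $\theta(v_I)$ be the probability that a uniform $D$-tuple is blocking given its coordinates in $I$. Suppose that $\theta(\emptyset)>K^{-q}$, and choose $(I,v_I)$ maximizing $K^{-|I|}\theta(v_I)$. Then $|I|<q$, and fixing $j$ more coordinates multiplies $\theta(v_I)$ by at most $K^j$. Sample $r'$ uniform candidates for each coordinate outside $I$, and let $X$ count the blocking tuples that they form with $v_I$. Sorting pairs of tuples by their common candidates gives
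\[
\E X^2\leq(1+K/r')^D(\E X)^2<2(\E X)^2.
\]
Hence $\P\{X>0\}>1/2$. As at most $r$ vertices were sampled, this contradicts Step 1.
\end{proof}

Let $p(t,k,N)$ be the probability that $Z(G_n(t)-U)\geq N$ for some set $U$ of at most $k$ vertices.

\begin{lemma}\label{l.halve}
Fix $q\geq3$ and $t_1>0$. There is $\delta_0>0$ such that for all large $n$, all real $k=\delta n\in[1,\delta_0n]$, all $2\delta^{1/5}\leq t\leq t_1$ and all $N>0$,
\begin{equation}
p\big(t-2\delta^{1/5},k/2,Ne^{-n\delta^{5/8}}\big)\geq p(t,k,N)-3n^{-1/20}.
\end{equation}
\end{lemma}

\begin{proof}
Let $G=G_n(t-2\delta^{1/5})$, $s_1=\delta^{1/5}n$ and $T=\delta^{-3/4}$. Adding $\Gamma_{s_1}$ to $G$ and discarding loops gives $G_n(t)$. For $U\subset[n]$, let $\TT^U$ be the set of proper colorings of $G-U$, let $N_U=Ne^{\sqrt T(|U|-k)}$, and define
\[
\Psi(U)=\max_{0\leq s\leq s_1}e^{s/(10T)}\,\P\big\{|\TT^U[\Gamma_s]|\geq N_U\mid G\big\}.
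\]

\step{1: choosing the deleted set.}
With probability at least $p(t,k,N)-1/n$, the event defining $p(t,k,N)$ has conditional probability at least $1/n$ given $G$. We work on this event. There are at most $(e/\delta)^k$ sets of size at most $k$, and $\Gamma_{s_1}$ has no loop with probability at least $1/e$. Some such set therefore satisfies
\[
\log\Psi(U)-3|U|\geq\tfrac1{10}k\delta^{-1/20}-k\log(e/\delta)-\log n-1-3k\geq1,
\]
where we used that $\log n\leq k\log(e/\delta)$. From now on, let $U^*$ maximize $\log\Psi(U)-3|U|$ over all subsets of $[n]$. Then $U=U^*$ satisfies
\begin{equation}\label{e.opt}
\Psi(U)\geq e\quad\text{and}\quad\Psi(U\setminus\{u\})\leq e^{-3}\Psi(U)\ \text{ for all }u\in U.
\end{equation}
In particular $Z(G-U^*)\geq Ne^{-k\sqrt T}=Ne^{-n\delta^{5/8}}$.

\step{2: bounding its size.}
Fix a deterministic set $U$, and condition on $G-U$ with $\Psi(U)\geq e$. The optimal $s$ in $\Psi(U)$ is at least $10T$. Let $\TT$ be distributed as $\TT^U[\Gamma_{s-T}]$ conditioned on having at least $N_U$ elements. By optimality of $s$, we have $|\TT[\Gamma_T]|\geq N_U$ with probability at least $e^{-1/10}\geq0.9$. So $\TT$ satisfies the hypothesis of Lemma \ref{l.replace} with probability at least $0.6$.

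The neighbors of $u\in U$ outside $U$ can be generated by a set $J$ of uniform vertices whose number is Poisson with mean at most $t_1$. By Lemma \ref{l.replace} and Markov's inequality, outside a set of $J$'s of probability $CT^{-q/2}\leq C\delta^{9/8}$, we have $|\TT_J|\geq N_{U\setminus\{u\}}$ with probability at least $1/2$ over $\TT$. Independently, $\Gamma_{s-T}$ avoids $u$ with probability at least $e^{-2}$. Giving $u$ the color $1$ shows that, for such $J$,
\[
\Psi(U\setminus\{u\})\geq\tfrac12e^{-2.1}\Psi(U)>e^{-3}\Psi(U).
\]
The sets $J$ are independent for different $u\in U$, so \eqref{e.opt} has probability at most $(C\delta^{9/8})^{|U|}$. The probability that it holds for some $U$ with $|U|>k/2$ is at most
\[
\sum_{j>k/2}\binom nj(C\delta^{9/8})^j\leq\sum_{j>k/2}\delta^{j/10}\leq2n^{-1/20}.
\]
For the last inequality, consider separately the cases $k\leq\sqrt n$ and $k>\sqrt n$.
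\end{proof}

\begin{proof}[Proof of Theorem \ref{t.zero}]
Fix $s<s'<\Phi(t)$ and a small $\delta>0$. For every $\beta$, we have $Z_\beta(G_n(t))\geq2e^{ns'}$ with high probability. If $\beta$ is large, the configurations with more than $\delta n$ monochromatic edges contribute at most $e^{ns'}$. Each of the others becomes proper once $\delta n$ vertices are deleted, so $p(t,\delta n,e^{ns'}(eq/\delta)^{-\delta n})$ tends to one. Apply Lemma \ref{l.halve} until $k<1$. This takes $O(\log n)$ steps. In total, it lowers $t$ by $O(\delta^{1/5})$ and $n^{-1}\log N$ by $O(\delta^{5/8})$. The first claim follows, since for $t'>d$ we can couple $G_n(d)\subset G(n,d/n)\subset G_n(t')$, up to parallel edges. The second follows from the first and \eqref{e.conc}.
\end{proof}

\section{Construction of the Gibbs measure on clusters}\label{s.clusters}

In this section, we define clusters and show that a typical cluster is almost entirely frozen. From now on $q$ is large, and
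\[
\ell=\log q,\qquad\eps=\ell^{-1/3},\qquad I=\big[(2q-1)\ell-1.45,\,(2q-1)\ell\big].
\]
The first moment bound gives $d_q\leq(2q-1)\ell$. The symbols $o(1)$ and $O(1)$ refer to the limit of large $q$, uniformly in all other parameters. We write $o_n(1)$ for a quantity that tends to zero with $n$ at fixed $q$, in probability if it is random. An event of probability $o_n(1)$ is called \emph{negligible}, and $\E_v$ denotes the average over a uniform vertex.

For proper colorings $\sigma,\tau$ of a graph on $n$ vertices, let
\[
\eta_i(\sigma)=\frac qn|\sigma^{-1}(i)|-1\quad\text{and}\quad a_{ij}=\frac qn\big|\sigma^{-1}(i)\cap\tau^{-1}(j)\big|,
\]
and let $k(\sigma,\tau)$ be the number of entries $a_{ij}$ larger than $1-\eps$. A coloring is \emph{greedy} if every vertex has a neighbor of each color smaller than its own. The graph is \emph{good} if all its proper colorings $\sigma,\tau$ have the following properties.
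\begin{enumerate}[label=\textbf{G\arabic*}]
\item\label{G1} We have $\sum_i\eta_i(\sigma)^2\leq1/\ell$.
\item\label{G2} No entry $a_{ij}$ lies in $[\eps,1-\eps]$.
\item\label{G3} If $k(\sigma,\tau)<q$, then $\sum_ia_{ii}\leq q^{2/3}$.
\item\label{G4} If $k(\sigma,\tau)<q$, if $\sigma$ is greedy, and if $\eta_i(\sigma),\eta_i(\tau)\leq10^{-3}/\ell$ for all $i$, then $k(\sigma,\tau)=0$.
\end{enumerate}

\begin{proposition}\label{p.good}
There is $\rho_0=\rho_0(q)>0$ such that, for $t\in I$ and $n$ large, the graph $G_n(t)$ is good with probability at least $1-e^{-\rho_0n}$.
\end{proposition}

The proof is in Appendix \ref{a.first}. Write $\sigma\sim\tau$ if $a_{ii}>1/2$ for all $i$. A graph is \emph{clustered} if $\sim$ is an equivalence relation on its proper colorings, and the classes are then called \emph{clusters}. Good graphs are clustered by \ref{G1} and \ref{G2}. Adding an edge to a clustered graph gives a clustered graph, in which each cluster has shrunk or disappeared.

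In a cluster $\CC$, the \emph{list} of a vertex $v$ is $L_v=\{\sigma_v\mid\sigma\in\CC\}$, and $v$ is \emph{frozen} if $|L_v|=1$. The \emph{components} of $\CC$ are the connected components of the graph formed by the edges $uv$ with $L_u\cap L_v\neq\emptyset$. A frozen vertex is a component by itself. If $\sigma,\tau\in\CC$, then replacing $\sigma$ by $\tau$ on one component gives a proper coloring which is at least as close to $\sigma$ as $\tau$ is. Hence
\begin{equation}\label{e.product}
\CC\text{ is the product of its projections on its components.}
\end{equation}
We call $\CC$ \emph{rigid} if each color belongs to the list of at most $q^{-5/3}n$ unfrozen vertices. In a rigid cluster of a good graph, the proportion of vertices frozen to any given color is $(1+o(1))/q$.

For $x\in(0,1]$ and $h\in[0,1/q]$, we define
\begin{equation}
Z_\CC=\sum_{\sigma\in\CC}e^{h|\sigma^{-1}(1)|}\quad\text{and}\quad\NN(G)=\sum_\CC Z_\CC^x,
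\end{equation}
with $\NN(G)=0$ if $G$ is not clustered. The field $h$ is only needed for Lemma \ref{l.balance}. Under the Gibbs measure $\la\cdot\ra$, we sample a cluster $\CC$ with probability $Z_\CC^x/\NN$, and then $\sigma\in\CC$ with probability proportional to $e^{h|\sigma^{-1}(1)|}$. We fix $0<m\leq\min(1/q,\rho_0/(4\ell))$, and denote by $\bE$ the expectation with respect to the law of $G_n(t)$ tilted by $\NN^m$. We only use it when $\E\NN^m\geq1/2$. Since $\NN\leq q^{2n}$, the graphs that are not good contribute at most $e^{-\rho_0n/2}$ to $\E\NN^m$, and can be ignored.

\begin{lemma}\label{l.rigid}
Under $\bE\la\cdot\ra$, the cluster $\CC$ is rigid outside a negligible event, uniformly over $t\in I$, $x$ and $h$ such that $\E\NN^m\geq1/2$.
\end{lemma}

\begin{proof}
We compare with the planted model, and then construct a frozen core in that model.

\step{1: comparison.}
Condition on $\sigma$, which we may assume satisfies \ref{G1}, and write $V_c=\sigma^{-1}(c)$. The \emph{planted} graph is $G_n(t)$ with the edges inside each $V_c$ removed. With respect to its law, the conditional law of $G$ has a density proportional to
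\[
\1\{G\text{ is clustered}\}\,Z_{\CC(\sigma)}^{x-1}\,\NN(G)^{m-1},
\]
which is an increasing function of the edge set. Let $\CC'$ be the set of proper colorings $\tau$ with $|\tau^{-1}(c)\setminus V_c|\leq2\eps n/q$ for all $c$. In a good graph, $\CC(\sigma)\subset\CC'$. Define lists and rigidity for $\CC'$ as for a cluster. The event that $\CC'$ is rigid is increasing, so by the Harris inequality it suffices to show that it has high probability in the planted graph.

\step{2: the core.}
Let $k=\lceil\ell/100\rceil$. The expected number of sets of $j$ vertices that span at least $bj$ edges is at most $[\frac{en}j(\frac{etj}{2bn})^b]^j$. If $R_0$ is large in terms of $q$, then with high probability there is no such non-empty set with
\begin{equation}\label{e.sparse}
b=3/2\ \text{ and }\ j\leq3n/R_0,\qquad\text{or}\qquad b=k/2\ \text{ and }\ j\leq4\eps n/q.
\end{equation}
Let $C_0=[n]$, and let $C_{R+1}\subset C_R$ be the set of vertices $v$ with at least $k+2$ neighbors in $C_R\cap V_c$ for every $c\neq\sigma_v$. Locally, the planted graph is a Galton-Watson tree in which a vertex has a Poisson number of children of each other color, with mean $(2+o(1))\ell$. Declare every vertex of this tree $0$-stable, and call it $(R+1)$-stable if it has $k+2$ children of each other color that are $R$-stable. An $R$-stable root corresponds to a vertex of $C_R$. A Poisson variable of mean $(2+o(1))\ell$ is smaller than $k+2$ with probability at most $q^{-7/4}$. By induction on $R$, a vertex thus lacks $R$-stable children of a given color with probability at most $q^{-7/4}$, and fails to be $R$-stable with probability at most $q^{-3/4}$. By the law of large numbers for local statistics, the following holds with high probability for all $R\leq R_0$ and all $c$. We have $|V_c\setminus C_R|\leq2q^{-7/4}n$, and at most $2q^{-7/4}n$ vertices outside $V_c$ have fewer than $k+2$ neighbors in $C_R\cap V_c$.

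Choose $R<R_0$ with $|C_R\setminus C_{R+1}|\leq n/R_0$. Starting from $B=C_R\setminus C_{R+1}$, repeatedly add to $B$ any vertex with three neighbors in $B$. By \eqref{e.sparse}, this stops with $|B|\leq3n/R_0$. Every vertex of the \emph{core} $C_R\setminus B$ has at least $k$ neighbors of each other color in the core.

\step{3: the core is frozen.}
Suppose that $\tau\in\CC'$ differs from $\sigma$ on the core. Let $T_c$ and $T_c'$ be the sets of core vertices that respectively enter and leave the class $c$. Since $\sum|T_c|=\sum|T'_c|>0$, some $c$ has $T_c\neq\emptyset$ and $|T_c|\geq|T'_c|$. Each vertex of $T_c$ has $k$ neighbors in $T'_c$, so $T_c\cup T'_c$ contradicts \eqref{e.sparse}. It follows that an unfrozen vertex with $c$ in its list either lies in $B\cup(V_c\setminus C_R)$, or lies outside $V_c$ and has fewer than $k+2$ neighbors in $C_R\cap V_c$. There are at most $q^{-5/3}n$ such vertices.
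\end{proof}

The free energy of the clusters is defined, with $h=0$, by
\begin{equation}
\phi(x,t)=\liminf_{n\to\infty}\frac1{mn}\log\E\NN\big(G_n(t)\big)^m.
\end{equation}
Where it is finite, it is $\ell$-Lipschitz in $x$. If $e$ denotes a uniform edge, then
\[
\partial_t\E\NN^m=\frac{n-1}2\,\E\big[\NN(G+e)^m-\NN(G)^m\big],
\]
and therefore, for $t\in I$,
\begin{equation}\label{e.tlip}
-\frac n2\E\NN^m\leq\partial_t\E\NN^m\leq ne^{-\rho_0n/2}.
\end{equation}

\begin{lemma}\label{l.start}
If $t\in I$ and $t<d_q$, then $\phi(x,t)\geq(d_q-t)/(5q)$ for all $x\in(0,1]$.
\end{lemma}

\begin{proof}
Let $t<t'<d_q$. On $[t,t']$ the graph is good and colorable with high probability, so $\E\NN^m\geq1/2$. A uniform edge destroys a rigid cluster with probability at least $1/(2q)$, by joining two vertices frozen to the same color. Lemma \ref{l.rigid} and the inequality $(1-a)^m\leq1-ma$ give $\partial_t\log\E\NN^m\leq-mn/(5q)$. It remains to integrate over $[t,t']$.
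\end{proof}

\section{Cavity computations for the clusters}\label{s.cavity}

In this section, we describe the effect of adding a vertex, and obtain the a priori estimates needed for the contraction argument. Here and in the next section, we fix $x\in(0,1]$, a point $t_*$ in the interior of $I$, and $s_0>0$, under the following assumption.
\begin{enumerate}[label=\textbf{H}]
\item\label{H} The bound \eqref{e.conc} holds near $t_*$ for some $\rho\geq4m\ell$, and $\phi(x,t_*)>xs_0$.
\end{enumerate}
All limits are taken as $n\to\infty$ and $t\to t_*$ jointly. By \eqref{e.tlip}, there is $h_0\in(0,1/q]$ with $\E\NN^m\geq e^{mn(xs_0+3h_0)}$. Outside an event that is negligible under $\bE$, we then have $\NN\geq e^{n(xs_0+2h_0)}$ and $Z\leq e^{ns_0}$. Hence, for $0\leq h\leq h_0$,
\begin{equation}\label{e.uncond}
\text{every cluster has Gibbs probability at most }e^{-h_0n}.
\end{equation}

We next decompose the Gibbs measure. If $h=0$, let $K=(\log n)^\theta$ with $\theta$ uniform on $[1/3,2/3]$. If $h>0$, let $K=0$. A vertex, or its component, is \emph{large} if this component has more than $K$ vertices. The \emph{mark} $\omega_v\in\X$ is $e_{\sigma_v}$ if $v$ is large, and is the law of $\sigma_v$ given $\CC$ otherwise. Marks take at most $e^{C_q(K+1)}$ values. Choose $j$ uniformly in $\{1,\ldots,\lfloor\log n\rfloor\}$, and \emph{pin} $j$ independent uniform vertices. The \emph{state} $\alpha$ is the list of their marks. We write $p_\alpha$ for its Gibbs probability, $P_v^\alpha$ for the law of $\omega_v$ given $\alpha$, and $z_v^\alpha=\int\mu\ud P_v^\alpha(\mu)$. By \eqref{e.product}, $z_v^\alpha$ is the law of $\sigma_v$ given $\alpha$.

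Let $v_1,\ldots,v_D$ be a Poisson$(t)$ number of independent uniform vertices, and let $\E_0$ be the expectation over them. Joining a new vertex $0$ to these vertices turns $G=G_n(t)$ into $G^+=G_{n+1}(t+t/n)$. From now on, $\bE$ includes $\E_0$ and the average over $K$ and the pinned vertices. A superscript $+$ refers to the graph $G^+$.

\begin{lemma}\label{l.pin}
The law of $(\omega_{v_1},\ldots,\omega_{v_D})$ given $\alpha$ is within total variation distance $o_n(1)$ of the product of the $P_{v_i}^\alpha$. The same holds for any fixed number of uniform vertices. Outside a negligible event, for all $c$,
\begin{equation}\label{e.typ}
\frac{1-o(1)}q\leq\E_vP_v^\alpha(e_c)\leq\E_vz_v^\alpha(c)\leq\frac{1+o(1)}q\quad\text{and}\quad\E_v|z_v^\alpha|^2\leq2q^{-1/3}.
\end{equation}
\end{lemma}

\begin{proof}
Let $H_j$ be the expected entropy of the mark of a uniform vertex given the marks of $j$ uniform vertices. This sequence is non-increasing, and $H_0\leq C_q(1+(\log n)^{2/3})$. Given $j$ and $D$, the expected relative entropy of the joint law with respect to the product law is $\sum_{i<D}(H_j-H_{j+i})$. Its average over $j$ is at most $D^2H_0/\lfloor\log n\rfloor$, and Pinsker's inequality gives the first claim.

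The first part of \eqref{e.typ} follows from \ref{G1} and Lemma \ref{l.rigid}. For the second, sample $\sigma$ and $\tau$ independently given $\alpha$, so that $a_{cc}$ has conditional mean $q\E_vz_v^\alpha(c)^2$. If $k(\sigma,\tau)=q$, then $\tau$ lies in one of $q!$ clusters determined by $\sigma$. By \eqref{e.uncond}, this has probability at most $q!\,e^{-h_0n}$ times the number of states, which is $o_n(1)$. We conclude using \ref{G3}.
\end{proof}

We call $\alpha$ \emph{typical} if \eqref{e.typ} holds. When $G$ and $G^+$ are good, the clusters of $G^+$ are the non-empty sets $\CC^+$ of extensions of the clusters $\CC$ of $G$. Let $A$ be the set of colors to which no $v_i$ is frozen in $\CC$, and set
\[
\mathsf w=Z_{\CC^+}/Z_\CC\leq e^h|A|\quad\text{and}\quad S=\la\mathsf w^x\ra=\NN(G^+)/\NN(G).
\]
For any bounded function $F$ of the enlarged graph and its cluster,
\begin{equation}\label{e.cavity}
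\bE^+\la F\ra^+=\frac{\bE\big[S^{m-1}\la\mathsf w^xF(\CC^+)\ra\big]}{\bE S^m}+o_n(1),
\end{equation}
where the integrand is zero if $S=0$. The main difficulty is that $S$ may be very small. We control it through the probability $B_\alpha$ that independent colors with laws $z_{v_1}^\alpha,\ldots,z_{v_D}^\alpha$ do not cover $[q]$. Write $\M_\alpha$ and $W_\alpha$ for \eqref{e.M} and its mass, evaluated at $(P_{v_i}^\alpha)_{i\leq D}$. The inequality $w^x\geq\min(w,1)$, \eqref{e.product} and Lemma \ref{l.pin} give
\begin{equation}\label{e.SB}
W_\alpha\geq B_\alpha\quad\text{and}\quad S\geq\la B_\alpha\ra-o_n(1).
\end{equation}
The events that different colors are missed are pairwise negatively correlated, so the second moment inequality gives
\begin{equation}\label{e.BT}
\frac1{B_\alpha}\leq1+\Big(\sum_c\prod_{i\leq D}\big(1-z_{v_i}^\alpha(c)\big)\Big)^{-1}.
\end{equation}
Let $\BB_\alpha$ be the event that $D>t+q^{3/4}$ or $\sum_i|z_{v_i}^\alpha|^2>q^{3/4}$. Let $\BB$ be the event that the typical states for which $\BB_\alpha$ occurs have total Gibbs probability larger than $1/q$.

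\begin{lemma}\label{l.denominator}
Outside $\BB_\alpha$, we have $B_\alpha\geq(1-o(1))/q$. Outside $\BB$ and a negligible event, we have $S\geq(1-o(1))/q$. If $\alpha$ is typical and $\zeta$ is a non-negative function on the vertices, then
\begin{equation}\label{e.bad}
\E_0\Big[\1_{\BB\cup\BB_\alpha}(1+D)16^{D/q}\Big(\E_v\zeta(v)+\sum_{i\leq D}\zeta(v_i)\Big)\Big]\leq q^{-100}\,\E_v\zeta(v).
\end{equation}
The same bound holds with $\BB$ alone, and $S^m/\bE S^m\leq1+o(1)$.
\end{lemma}

\begin{proof}
Outside $\BB_\alpha$, at most $4q^{3/4}$ colors have $z_{v_i}^\alpha(c)>1/2$ for some $i$. For the other colors we use $-\log(1-z)\leq z+z^2$ and Jensen's inequality. The sum in \eqref{e.BT} is then at least
\[
(q-4q^{3/4})\exp\Big(-\frac{t+2q^{3/4}}{q-4q^{3/4}}\Big)=\frac{1-o(1)}q.
\]
With \eqref{e.SB}, this gives the first two claims. If $\alpha$ is typical, then $\sum_i|z_{v_i}^\alpha|^2$ has mean at most $4\ell q^{2/3}$. By Chernoff's bound, $\BB_\alpha$ has probability at most $e^{-q^{1/3}}$, even after an arbitrary vertex is added to $v_1,\ldots,v_D$. By Markov's inequality, the same holds for $\BB$ up to a factor $q$. Now \eqref{e.bad} follows from the Mecke formula \cite[Theorem 4.1]{LP} and the Cauchy-Schwarz inequality, because $(2+D)16^{D/q}$ has second moment $q^{O(1)}$. The last claim holds since $S\leq2q$ and $m\leq1/q$.
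\end{proof}

Since $S^{m-1}a\leq a^m$ for $0\leq a\leq S$, an error $o_n(1)$ inside the Gibbs average in \eqref{e.cavity} has no effect in the limit. In particular, negligible events concerning $\CC$ remain negligible in the enlarged system.

The bound \eqref{e.typ} still allows two clusters to share a whole color class. To exclude this through \ref{G4}, we need a better bound on the class sizes than \ref{G1}.

\begin{lemma}\label{l.balance}
Let $h=0$. Outside a negligible event, for all $c$,
\begin{equation}\label{e.typ2}
\E_vz_v^\alpha(c)^2\leq2\eps/q.
\end{equation}
\end{lemma}

\begin{proof}
We first show that $\eta_c(\sigma)\leq o(1/\ell)$ outside a negligible event. It suffices to do so for $c=1$ and in the enlarged system.

\step{1: the class size in a small field.}
Let $N_1=|\sigma^{-1}(1)|$ and $\Lambda(h)=\log\E\NN(G^+)^m$. Differentiating shows that $\Lambda'=mx\,\bE^+\la N_1\ra^+$, and that $\Lambda''$ is at least $(mx)^2$ times the variance of $N_1$ under $\bE^+\la\cdot\ra^+$. As $0\leq\Lambda'\leq n+1$, there is $h\in[h_0/2,h_0]$, depending on $n$, at which $N_1/(n+1)$ is within $o_n(1)$ of its mean $\pi$. Outside a negligible event, $\CC$ is then rigid and has at least $(\pi-2q^{-5/3})n$ vertices frozen to the color $1$. Given such a cluster, the events $\{c\in A\}$ are independent, and
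\[
\E_0\big[\mathsf w^x\1\{1\in A\}\big]\leq e^h\,\E_0\big[|A|\1\{1\in A\}\big]\leq(1+o(1))e^{-t\pi}.
\]
By exchangeability, $\pi$ is the probability that $\sigma_0=1$, which requires $1\in A$. So \eqref{e.cavity} and Lemma \ref{l.denominator} give $\pi\leq(1+o(1))qe^{-t\pi}+q^{-99}$. Writing $\pi=(1+\eta)/q$, this reads $1+\eta\leq(1+o(1))e^{-2\ell\eta}+o(1)$, and forces $\eta\leq o(1/\ell)$.

\step{2: removing the field.}
Let $N_*=(n+1)(\pi+q^{-2})$. At zero field, the Gibbs probability that $N_1\geq N_*$ is at most $e^{-xhN_*}\NN_h/\NN_0$, where the subscript indicates the field. A probability is at most its $m$-th power. Averaging and using the convexity of $\Lambda$, we find that this event has probability at most
\[
\exp\big(\Lambda(h)-\Lambda(0)-mxhN_*\big)\leq\exp\big(-mxhnq^{-2}\big).
\]

\step{3: overlaps.}
Take $\sigma,\tau$ as in the proof of Lemma \ref{l.pin}. A coloring $\sigma'$ that minimizes $\sum_v\sigma'_v$ in the cluster of $\sigma$ is greedy. By rigidity, each of its classes differs from that of $\sigma$ in at most $q^{-5/3}n$ vertices. Outside a negligible event, \ref{G4} thus applies to $\sigma'$ and $\tau$. Together with \ref{G2}, it gives $a_{cc}(\sigma,\tau)\leq\eps+q^{-2/3}$, and \eqref{e.typ2} follows.
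\end{proof}

\section{Replica symmetry of the Gibbs measure on clusters}\label{s.RS}

In this section, we show under \ref{H} that the marks of distinct random vertices are asymptotically independent, without any conditioning on the state. We take $h=0$, and include \eqref{e.typ2} in the definition of a typical state.

For a signed measure $\delta$ on $\X$, let $|\delta|$ be its total variation norm, and let $[\delta]_c$ be that of its restriction to $\{\mu(c)>0\}$. We write $\|\delta\|_p$ for the $\ell^p$ norm of the vector $([\delta]_c)_{c\in[q]}$, so that
\[
|\delta|\leq\|\delta\|_1\leq\sqrt q\,\|\delta\|_2\quad\text{and}\quad\|\delta\|_2\leq\sqrt q\,|\delta|.
\]
We denote by $\bar\delta$ the average of $\delta$ over permutations of the colors, and set $\delta^\perp=\delta-\bar\delta$. The same notation applies to vectors in $\mathbb R^q$, whose Euclidean norm is $|\cdot|$. Finally, let $\varphi(\mu)=(1-(1-\mu(c))^x)_{c\in[q]}$, so that $0\leq\varphi(\mu)\leq\mu$. With $a_\alpha=\E_v\|(P_v^\alpha)^\perp\|_2^2$, we define
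\begin{align*}
\mathsf a&=\bE\la a_\alpha\ra, & \mathsf b&=\bE\big\la|\E_v\varphi(\omega_v)^\perp|^2\big\ra,\\
\mathsf c&=\bE\big\la\E_v|L_v|\1\{v\text{ is large}\}\big\ra, & \mathsf d&=\bE\sum_{\alpha,\beta}p_\alpha p_\beta\,\E_v\|P_v^\alpha-P_v^\beta\|_1.
\end{align*}
These measure the breaking of color symmetry at a vertex, the global imbalance between colors, the presence of large components, and the dependence on the state.

\begin{proposition}\label{p.RS}
Under \ref{H}, the quantities $\mathsf a$, $\mathsf b$, $\mathsf c$ and $\mathsf d$ tend to zero.
\end{proposition}

We start by splitting the measure \eqref{e.M} into an explicit frozen part and a remainder,
\begin{equation}
\M=\sum_cY_c\,\delta_{e_c}+\RR,\qquad Y_c=\prod_{i\leq D}\big(1-y_i(c)\big),\qquad y_i=\int\varphi\ud P_i.
\end{equation}
Let $F_c=\prod_i(1-P_i(e_c))\geq Y_c$. The remainder $\RR$ is the integral of $\mathsf r=w^x\delta_{(w_c/w)_c}-\sum_cw_c^x\delta_{e_c}$. If $A'=\{c\mid w_c>0\}$, then
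\[
[\mathsf r]_c\leq(|A'|+1)\1\{c\in A',\ |A'|\geq2\},
\]
and $A'$ contains a given set of colors with probability at most the product of the corresponding $F_c$. Moreover, adding a vector $\mu_i$ that vanishes on $A'$ does not change $\mathsf r$. The derivative $\partial_i\RR$ of $\RR$ with respect to $P_i$, in a direction $\delta_i$ of total mass zero, therefore satisfies
\begin{equation}\label{e.dR}
[\partial_i\RR]_c\leq2\Big(3+\sum_jF_j\Big)\sum_{j\neq c}\big([\delta_i]_c+[\delta_i]_j\big)F_cF_j,
\end{equation}
where the $F_j$ are computed without the index $i$.

Suppose now that $P_i=P_{v_i}^\alpha$ for a typical state $\alpha$. By \eqref{e.typ} and \eqref{e.typ2}, for each fixed integer $p\geq1$,
\begin{equation}\label{e.moments}
\E_0F_c^p\leq\exp\big(-pt\,\E_vP_v^\alpha(e_c)+p^2t\,\E_vP_v^\alpha(e_c)^2\big)\leq q^{-2p+o(1)}.
\end{equation}
This remains true if the $P_v^\alpha$ are symmetrized, or replaced by a convex combination of such families. We set $X_\alpha=\sum_i\|(P_{v_i}^\alpha)^\perp\|_2^2$ and $u_\alpha=\E_v(\int\varphi\ud P_v^\alpha)^\perp$, and note that $|u_\alpha|^2\leq a_\alpha$.

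\begin{lemma}\label{l.linear}
If $\alpha$ is typical, then $\|\M_\alpha^\perp\|_2^2\leq4q^4DX_\alpha$, and
\begin{align}
\E_0\|\M_\alpha^\perp\|_2^2&\leq q^{-3+o(1)}a_\alpha+q^{-2+o(1)}|u_\alpha|^2,\label{e.lin1}\\
\E_0\Big(u_\alpha\cdot\int\varphi\ud\M_\alpha\Big)_+&\leq q^{-3/2+o(1)}a_\alpha.\label{e.lin2}
\end{align}
\end{lemma}

\begin{proof}
We drop the index $\alpha$. Replacing each $P_i$ by $\bar P_i$ makes $\M$ symmetric, and changes it by at most $q\sum_i|P_i^\perp|$ in total variation. This gives the first bound. The same replacement makes $\RR$ symmetric. Integrate \eqref{e.dR} along the segment from $(\bar P_i)$ to $(P_i)$, and apply the Cauchy-Schwarz inequality to the sums over $i$ and $j$. The Mecke formula, H\"older's inequality and \eqref{e.moments} then give
\[
\E_0\|\RR^\perp\|_2^2\leq Ct^2q^2\cdot q^{-8+o(1)}a=q^{-4+o(1)}a.
\]

Next, write $y_v=\int\varphi\ud P_v$. We have $\E_0Y_c=\exp(-t\E_vy_v(c))$, which is a decreasing function of $u(c)$. Using \eqref{e.typ}, we obtain
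\begin{equation}\label{e.sign}
u\cdot\E_0Y\leq0\quad\text{and}\quad|\E_0Y^\perp|\leq q^{-1+o(1)}|u|.
\end{equation}
Adding a neighbor $v$ changes $Y_c$ by $-y_v(c)Y_c$. The coordinates of $\bar y_v$ are equal and at most $1/q$, while $|y_v^\perp(c)|\leq[P_v^\perp]_c$. The Poincar\'e inequality for Poisson processes \cite[Theorem 18.7]{LP} bounds a variance by the integrated squared effect of adding a point. Here it gives
\[
\E_0|Y^\perp-\E_0Y^\perp|^2\leq2tq^{-2}\,\E_0|Y^\perp|^2+2tq^{-4+o(1)}a.
\]
By \eqref{e.sign}, the left-hand side is thus at most $q^{-3+o(1)}a$. So $\xi=|Y^\perp-\E_0Y^\perp|+\|\RR^\perp\|_2$ satisfies $\E_0\xi^2\leq q^{-3+o(1)}a$. To conclude, observe that $\|\M^\perp\|_2\leq|\E_0Y^\perp|+\xi$, and that $u\cdot\int\varphi\ud\M\leq u\cdot\E_0Y+|u|\xi\leq|u|\xi$.
\end{proof}

The next lemma allows us to divide by $S$. It rests on the fact that $S$ can only be very small when color symmetry is strongly broken at some neighbor.

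\begin{lemma}\label{l.divide}
If $0\leq N\leq4qS$ and $N\leq N'+o_n(1)$ with $N'\geq0$, then
\begin{equation}
\frac{\bE[S^{m-1}N]}{\bE S^m}\leq3q\,\bE N'+4\,\bE\big[\1_\BB4^{D/q}N'\big]+q^{-90}\mathsf a+o_n(1).
\end{equation}
\end{lemma}

\begin{proof}
As noted after Lemma \ref{l.denominator}, we may assume that $N\leq N'$ and ignore negligible events. Outside $\BB$, we have $N/S\leq2qN'$. If $X_\alpha<1/16$, then $z_{v_i}^\alpha(c)\leq1/2$ for all $i$ and $c$. Considering a color with $\sum_iz_{v_i}^\alpha(c)\leq D/q$ then shows that
\begin{equation}\label{e.tier2}
B_\alpha\geq4^{-D/q}\quad\text{whenever}\quad X_\alpha<1/16.
\end{equation}
If $\la X_\alpha\ra<1/32$, then \eqref{e.SB} and \eqref{e.tier2} give $S\geq4^{-D/q}/3$. Otherwise, $N/S\leq128q\la X_\alpha\ra$, and the contribution of this case on $\BB$ is bounded by \eqref{e.bad}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p.RS}]
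We bound each quantity for $G^+$ in terms of those for $G$. By exchangeability, the uniform vertex in their definitions can be taken to be $0$. Up to a negligible event, both systems use the same pinned vertices and the same notion of a large component.

\step{1: the cavity equation.}
Since $\theta$ is independent of the cluster, for each fixed $M$ the probability that a uniform vertex has a component of size in $(K/M,K]$ is $o_n(1)$. Outside a negligible event, the neighbors $v_i$ that are not large thus lie in distinct components, which contain no pinned vertex and have total size at most $K-1$.

Let $R$ be the number of large neighbors. If $R=0$, then \eqref{e.product} shows that $\mathsf w=w$ and $\omega_0=(w_c/w)_c$, computed from $\mu_i=\omega_{v_i}$. In that case, the joint law of the marks outside the components of the neighbors is also unchanged. Let $\M_\alpha^+(\cdot)$ be $S$ times the probability under $\la\cdot\ra^+$ that the state is $\alpha$ and that $\omega_0\in\cdot$. Lemma \ref{l.pin} gives
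\begin{equation}\label{e.caveq}
\sum_\alpha\big|\M_\alpha^+-p_\alpha\M_\alpha\big|\leq2q\la R\ra+o_n(1).
\end{equation}
Note that $\bE\la R\ra\leq t\mathsf c$. In the choices of $N'$ below, averages over states and clusters are restricted to typical states and rigid clusters, at a cost of $o_n(1)$.

\step{2: large components.}
Lists can only shrink when the vertex $0$ is added. If $0$ is large, then $|A|\geq2$ and, outside a negligible event, the list of some large neighbor meets $A$. As $|L_0|\leq|A|$ and $\mathsf w^x\leq|A|$, we can bound $\mathsf c^+$ by Lemma \ref{l.divide} with
\[
N'=\Big\la\sum_{i\leq D}\1\{v_i\text{ is large}\}\sum_{c\in L_{v_i}}|A|^2\1\{c\in A,\ |A|\geq2\}\Big\ra.
\]
Given the cluster, the set $A$ is independent of the large neighbors, and contains the colors independently with probabilities $q^{-2+o(1)}$. Hence $\bE N'\leq tq^{-3+o(1)}\mathsf c$. Using \eqref{e.bad} for the term involving $\BB$, we obtain
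\begin{equation}\label{e.c}
\mathsf c^+\leq q^{-1+o(1)}\mathsf c+q^{-90}\mathsf a+o_n(1).
\end{equation}

\step{3: color symmetry.}
Up to $o_n(1)$, the quantity $\mathsf a^+$ is the ratio in Lemma \ref{l.divide} for $N=\sum_\alpha\|(\M_\alpha^+)^\perp\|_2^2/|\M_\alpha^+|$. The map $\M\mapsto\|\M^\perp\|_2^2/|\M|$ is $12q$-Lipschitz in total variation on non-negative measures. By \eqref{e.caveq}, we can take
\[
N'=\big\la\|\M_\alpha^\perp\|_2^2/W_\alpha\big\ra+24q^2\la R\ra.
\]
The ratio in this expression never exceeds $4q^2$. Using \eqref{e.SB}, Lemma \ref{l.denominator}, \eqref{e.tier2} and the first bound in Lemma \ref{l.linear}, we get
\[
\|\M_\alpha^\perp\|_2^2/W_\alpha\leq2q\|\M_\alpha^\perp\|_2^2+\1_{\BB_\alpha}q^5D\,4^{D/q}X_\alpha.
\]
All terms that contain $\1_\BB$ or $\1_{\BB_\alpha}$ are controlled by \eqref{e.bad}. Since $\bE\la|u_\alpha|^2\ra\leq\mathsf b$, the estimate \eqref{e.lin1} yields
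\begin{equation}\label{e.a}
\mathsf a^+\leq q^{-1+o(1)}\mathsf a+q^{o(1)}\mathsf b+q^5\mathsf c+o_n(1).
\end{equation}

By exchangeability, $\mathsf b^+=\bE^+\la\E_v\varphi(\omega_v)^\perp\cdot\varphi(\omega_0)\ra^+$. By Lemma \ref{l.pin} for two vertices, $\E_v\varphi(\omega_v)^\perp=u_\alpha+o_n(1)$, and adding the vertex $0$ changes this average by $o_n(1)$ when $R=0$. We apply Lemma \ref{l.divide} to the positive part of the numerator, with
\[
N'=\Big\la\Big(u_\alpha\cdot\int\varphi\ud\M_\alpha\Big)_+\Big\ra+2q\la R\ra.
\]
We use \eqref{e.lin2} for the main term. On $\BB$, we use \eqref{e.bad} and the bound $u_\alpha\cdot\int\varphi\ud\M_\alpha\leq a_\alpha+\|\M_\alpha^\perp\|_2^2$. This gives
\begin{equation}\label{e.b}
\mathsf b^+\leq q^{-1/2+o(1)}\mathsf a+q^5\mathsf c+o_n(1).
\end{equation}
Each of $\mathsf a,\mathsf b,\mathsf c$ is bounded, and has the same limit superior as its counterpart for $G^+$. Substituting \eqref{e.c} and \eqref{e.b} into \eqref{e.a} gives $\limsup\mathsf a\leq q^{-1/2+o(1)}\limsup\mathsf a$. Hence $\mathsf a$, and then $\mathsf c$ and $\mathsf b$, tend to zero.

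\step{4: dependence on the state.}
We may now replace each $P_v^\alpha$ by the survey $\bar P_v^\alpha$, and the right-hand side of \eqref{e.caveq} is $o_n(1)$. For surveys, $F_c=F$ does not depend on $c$. We have $W\leq qF$, and \eqref{e.BT} gives
\begin{equation}\label{e.Theta}
1/W\leq\Theta:=1+q^{-1}(1-1/q)^{-D}.
\end{equation}
Every fixed $L^p$ norm of $\Theta$ is $O(q)$. If $\mathsf u$ is the uniform law on $\{e_1,\ldots,e_q\}$, then
\[
\M/W=\mathsf u+\big(\RR-\RR(\X)\mathsf u\big)/W.
\]
We have $\|\RR\|_1\leq3q^2F^2$. For a symmetric direction $\delta_i$, the bound \eqref{e.dR} gives
\[
\|\partial_i\RR\|_1\leq4q(3+qF)F^2\|\delta_i\|_1\quad\text{and}\quad|\partial_iW|\leq F\|\delta_i\|_1+\|\partial_i\RR\|_1.
\]
Consequently,
\[
\|\partial_i(\M/W)\|_1\leq2\Theta\|\partial_i\RR\|_1+2\Theta^2\|\RR\|_1|\partial_iW|\leq\Xi\,\|\delta_i\|_1,
\]
where $\Xi$ depends only on the other neighbors. Along the segment between the surveys of two typical states, every fixed $L^p$ norm of $\Xi$ is at most $q^{-2+o(1)}$ by \eqref{e.moments}. In the enlarged system, the weight $p_\alpha$ is multiplied by $W_\alpha/\la W_\beta\ra\leq qF\Theta$, whose $L^p$ norms are $q^{o(1)}$. Integrating along the segment, and using the Mecke formula and H\"older's inequality, we conclude that $\mathsf d^+\leq tq^{-2+o(1)}\mathsf d+o_n(1)$. Thus $\mathsf d$ also tends to zero.
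\end{proof}

\section{Hopf-Lax formula for the number of colorings}\label{s.HL}

In this section, we turn Proposition \ref{p.RS} into a lower bound on $\phi$, and deduce the main results by continuity arguments in $x$ and $t$. Let $\mathcal K$ be the set of $\nu\in\Pr(\Sur)$ such that $\int P\{0<\mu(1)<1\}\ud\nu(P)\leq2q^{-5/3}$, and define
\[
f_x^\circ(t)=\inf_{\nu\in\mathcal K}\PP_x(t,\nu)\geq f_x(t).
\]

\begin{proposition}\label{p.ASS}
There is $C=C(q)$ such that \ref{H} implies $\phi(x,t_*)\geq f_x^\circ(t_*)-Cm$.
\end{proposition}

\begin{proof}
Let $G=G_n(t)$ with $t=t_*n/(n+1)$. Adding a vertex gives $G_{n+1}(t_*)$, and multiplies $\NN$ by $S$. Adding a Poisson number of uniform edges $u_ju_j'$, with mean $t_*/2+o_n(1)$, gives $G_n(t_*)$ and multiplies $\NN$ by a factor $S'$. Let $P_v$ be the law of $\omega_v$ under $\la\cdot\ra$, which is a survey, and let $\nu_G=n^{-1}\sum_v\delta_{P_v}$. By \eqref{e.product}, Lemma \ref{l.pin} and Proposition \ref{p.RS},
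\[
S=W_x(P_{v_1},\ldots,P_{v_D})+o_n(1)\quad\text{and}\quad S'=\exp\Big(\sum_jg_x(P_{u_j},P_{u'_j})\Big)+o_n(1).
\]
Jensen's inequality gives $\log\bE S^m\geq m\,\bE\psi_x(t_*\nu_G)-o_n(1)$. The inequalities $\log a\leq a-1$ and $e^{-a}\leq1-a+a^2/2$ give
\[
\log\bE(S')^m\leq\frac{mt_*}2\,\bE\iint g_x\ud\nu_G\ud\nu_G+Cm^2+o_n(1).
\]
By Lemma \ref{l.rigid}, we have $\nu_G\in\mathcal K$ outside a negligible event. As $\PP_x$ is bounded,
\[
\log\E\NN\big(G_{n+1}(t_*)\big)^m-\log\E\NN\big(G_n(t_*)\big)^m\geq mf_x^\circ(t_*)-Cm^2-o_n(1).
\]
Summing over $n$ gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.main}]
By Proposition \ref{p.interp}, we have $\Phi\leq s\leq\Sigma$. Let $t_0=(2q-1)\ell-1.4$. By \eqref{e.cond}, we have $t_0<d_{q,\mathrm{cond}}\leq d_q$. For $d\leq t_0$, the convergence \eqref{e.RS} and the bound \eqref{e.conc} give $\Phi(d)\geq\Sigma(d)$, and the theorem follows.

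Let $t_0<t<d_q$ and $x_0=(d_q-t)/(10q\ell)$. We claim that
\begin{equation}\label{e.lower}
\Phi(t)\geq\inf_{x_0\leq x\leq1}\frac{f_x^\circ(t)}x.
\end{equation}
If not, choose $s_0$ strictly between the two sides. We have $0<s_0<\ell$, since $\Phi(t)\geq0$ and $f_1^\circ(t)=\Sigma(t)$. Take $\rho$ from \eqref{e.conc}. Choose $m\leq\rho/(4\ell)$ and $\delta>0$ so small that $f_x^\circ(t)-Cm\geq xs_0+\delta$ on $[x_0,1]$. The function $x\mapsto\phi(x,t)-xs_0$ is continuous, and it is positive at $x_0$ by Lemma \ref{l.start}. By Proposition \ref{p.ASS}, it takes no value in $(0,\delta)$. Hence $\phi(1,t)>s_0$. On the other hand, $\NN\leq Z\leq q^n$ and \eqref{e.conc} give $\E\NN^m\leq e^{mns_0}+1$. This contradiction proves \eqref{e.lower}.

Finally, fix $t_0<d<d_q$, and let $t$ decrease to $d$ in \eqref{e.lower}. Since $x_0$ stays bounded away from zero and $f_x^\circ$ is $1$-Lipschitz,
\begin{equation}\label{e.chain}
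\Phi(d)\geq\lim_{t\downarrow d}\Phi(t)\geq\inf_{0<x\leq1}\frac{f_x^\circ(d)}x\geq s(d)\geq\Phi(d).
\end{equation}
So $\Phi$ is right-continuous at $d$ with $\Phi(d)=s(d)$, and Theorem \ref{t.zero} applies.
\end{proof}

\begin{lemma}\label{l.asymp}
Uniformly over $x\in(0,1]$ and $t=(2q-1)\ell-\kappa\in I$,
\begin{equation}
f_x^\circ(t)=\frac{\kappa-2+2^x+o(1)}{2q}.
\end{equation}
\end{lemma}

\begin{proof}
Note that $\Sigma(t)=(\kappa+o(1))/(2q)$. Fix $\nu\in\mathcal K$. For a survey $P$ with law $\nu$, let $p=P(e_1)$ and $y=\int\varphi_1\ud P$. Then $p\leq y\leq1/q$ and $\E p\geq1/q-2q^{-5/3}$. With $F=\prod_i(1-p_i)$ and $Y=\prod_i(1-y_i)$ taken over the points of $\Pi_{t\nu}$, it follows that $\E F^aY^b=(1+o(1))q^{-2(a+b)}$ for fixed integers $a,b$. Let $\xi=1-W_x/(qY)$, so that
\[
\psi_x(t\nu)=\ell+t\,\E\log(1-y)+\E\log(1-\xi).
\]
The non-negative quantity $\sum_cw_c^x-w^x$ vanishes if $|A'|\leq1$. It is at most $2-2^x$ if $|A'|=2$, and at most $|A'|$ in general. Hence
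\[
0\leq\xi\leq(2-2^x)\frac{qF^2}{2Y}+\frac{q^2F^3}Y.
\]
By \eqref{e.Theta}, we have $-\log(1-\xi)\leq\xi+\xi^2qY\Theta$, so $\E\log(1-\xi)\geq-(2-2^x+o(1))/(2q)$.

Keeping only the pairs $(\mu,\mu')$ in which one of the vectors is a vertex of $\X$ gives
\[
e^{g_x(P,P')}\leq1-qyy'+q(y-p)(y'-p').
\]
The last term contributes $O(tq^{-7/3})=o(1/q)$ to $\PP_x$. Writing $M_k=\E(qy)^k$, we have
\[
t\,\E\log(1-y)-\frac t2\E\log(1-qyy')=\frac t2\sum_{k\geq1}\frac{M_k^2-2M_k}{kq^k}\geq\frac t2\log\Big(1-\frac1q\Big).
\]
This proves the lower bound. For the upper bound, take $\nu=\delta_{\mathsf u}$, for which $\PP_x(t,\nu)\leq\Sigma(t)-\E\xi$ and $Y=(1-1/q)^D$. Restricting to the event $|A'|=2$ gives
\[
qY\xi\geq(2-2^x)\binom q2\Big(\Big(1-\frac2q\Big)^D-q\Big(1-\frac3q\Big)^D\Big),
\]
and therefore $\E\xi\geq(2-2^x-o(1))/(2q)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c.explicit}]
Fix $\kappa\in(0,1.4)$, and let $t_1=(2q-1)\ell-\kappa$. If $\kappa<1$ and $q$ is large, then Lemma \ref{l.asymp} gives $\Phi(t_1)\leq s(t_1)=-\infty$, and so $d_q\leq t_1$.

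Suppose that $\kappa>1$. For large $q$, Lemma \ref{l.asymp} gives $\delta>0$ with $f_x^\circ\geq3\delta$ on $[t_0,t_1]$ for all $x$. Choose $x$ so small that $x\ell<\min(\delta,(d_q-t_0)/(5q))$, and take $m$ with $Cm\leq\delta$. For $s_0=\ell$, the bound \eqref{e.conc} holds with any $\rho$. The function $t\mapsto\phi(x,t)-x\ell$ is positive at $t_0$ by Lemma \ref{l.start}. It takes no value in $(0,\delta)$ by Proposition \ref{p.ASS}, and it decreases at rate at most $1/(2m)$ by \eqref{e.tlip}. It is therefore positive at $t_1$. Since $\NN\leq q^n$, the graph $G_n(t_1)$ is colorable with probability at least $q^{-mn}$ for large $n$. As $m$ can be taken arbitrarily small, \eqref{e.conc} forces $\Phi(t_1)\geq0$, and Theorem \ref{t.zero} gives $d_q\geq t_1$. The expansion of $s$ now follows from \eqref{e.chain} and Lemma \ref{l.asymp}.
\end{proof}

\appendix

\section{First moment estimates for pairs of colorings}\label{a.first}

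In this appendix, we prove Proposition \ref{p.good}. Related estimates for exactly balanced colorings appear in \cite{AN, COV}. We condition on the number $M$ of edges, which are then independent and uniform. Up to an exponentially small probability, $2M/n$ is within $10^{-3}$ of $I$, and we now use $t$ to denote $2M/n$. In particular, $\Sigma(t)\leq0.73/q$. There are only polynomially many matrices $(a_{ij})$. It thus suffices to show that the expected number of configurations with a given forbidden profile has a uniformly negative exponential rate.

\step{1: \ref{G1} and \ref{G2}.}
The rate for colorings with imbalance $\eta$ is at most
\[
\Sigma(t)+\frac t2\log\Big(1-\frac{|\eta|^2}{q(q-1)}\Big)\leq\frac{0.73-(1-o(1))\ell|\eta|^2}q,
\]
which gives \ref{G1}. Now consider two independent sets of sizes $(1+O(\ell^{-1/2}))n/q$, with an intersection of size $an/q$. Their entropy is $(2-a+O(\ell^{-1/2}))\ell/q$. The requirement that they contain no edge costs $(2-a^2+O(\ell^{-1/2}))\ell/q$. The difference is negative for $a\in[\eps,1-\eps]$, which gives \ref{G2}.

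\step{2: the rate for a pair.}
From now on, we only consider profiles that satisfy \ref{G1} and \ref{G2} and have $k=k(\sigma,\tau)<q$. Let $r=q-k$. The proportion of pairs of vertices that are bichromatic for both colorings is at most $(1-1/q)^2+(\sum a_{ij}^2-1)/q^2$. The rate is therefore at most $2\Sigma(t)+J/q$, where
\[
J=\sum_{i,j}\big(\Lambda a_{ij}^2-a_{ij}\log(qa_{ij})\big)-\Lambda,\qquad\Lambda=\frac{qt}{2(q-1)^2}=\ell+\Big(\frac32+o(1)\Big)\frac\ell q.
\]
Profiles with $J<-2$ can be discarded.

Call a row or column \emph{heavy} if it has an entry larger than $1-\eps$, and \emph{light} otherwise. There are $k$ heavy rows and $k$ heavy columns. Within a line, we give an entry the weight $\gamma=1/q$ if the line crossing it has the same type. Otherwise, we set $\gamma=r^{-1/2}$ in a heavy line and $\gamma=\sqrt r/q^2$ in a light line. The two weights of each entry have product $q^{-2}$. Hence $J$ is the average of
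\[
J_{\mathrm{row}}=\sum_iJ_i-\Lambda,\qquad J_i=\sum_j\big(\Lambda a_{ij}^2-a_{ij}\log(a_{ij}/\gamma_{ij})\big),
\]
and of the analogous quantity for columns. The two are bounded in the same way.

In a heavy row, write the large entry as $1+\eta_i-b$, where $0\leq b\leq2\eps$. The other entries have total weight at most $2\sqrt r$. Applying Jensen's inequality to them, and the bound $-a\log a\leq1-a$ to the large entry, we get
\[
J_i\leq(\ell-1)\eta_i+2\ell\eta_i^2+\Big(\frac32+o(1)\Big)\frac\ell q+b\Big(\log\frac{2e\sqrt r}{qb}+4\ell b\Big).
\]
The last term is $O(\sqrt r/q)$ if $b\leq1/\ell$, and is negative otherwise.

A light row has total weight $\gamma_*=\frac rq(1+\frac k{q\sqrt r})$. Let $\bar a_{ij}=(1+\eta_i)\gamma_{ij}/\gamma_*$ and $\chi(a,\bar a)=a\log(a/\bar a)-a+\bar a\geq0$. Then
\[
J_i\leq(1+\eta_i)\log\gamma_*-\eta_i+\Lambda\sum_ja_{ij}^2-\sum_j\chi(a_{ij},\bar a_{ij}).
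\]

\step{3: the case $r\leq q^{2/3}$.}
The sum of $\eta_i$ over heavy rows is opposite to its sum over light rows, so it is at most $\sqrt{r/\ell}$ in absolute value. In a light row, $\sum_ja_{ij}^2\leq2\eps$. Since $\log(q/r)\geq\ell/3$ and $r\log(q/r)\geq\ell$,
\[
J_{\mathrm{row}}\leq\Big(\frac12+o(1)\Big)\ell-(1-o(1))\,r\log(q/r)\leq-\ell/3.
\]
This case is therefore excluded.

\step{4: the case $r>q^{2/3}$.}
In a light row, $\bar a_{ij}\leq2/r$. The ratio $\chi(a,\bar a)/(a-\bar a)^2$ decreases in $a$, and evaluating it at $a=\eps$ shows that $\chi(a_{ij},\bar a_{ij})\geq3\ell(a_{ij}-\bar a_{ij})^2$. Moreover, $\bar a_{ij}$ takes its largest value on each of the $r$ light columns, so
\[
\sum_ja_{ij}^2\leq\sum_j(a_{ij}-\bar a_{ij})^2+(1+\eta_i)^2/r.
\]
We sum over rows, using $\sum_i\eta_i=0$ and $r\log\gamma_*\leq-rk/q+k\sqrt r/q$. The resulting coefficient of $\eta_i$ for a heavy row is $\ell-\log\gamma_*-2\Lambda/r\in[\ell/2,2\ell]$. Hence
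\begin{equation}\label{e.J}
J_{\mathrm{row}}\leq-(1-o(1))\frac{rk}q+3\ell\sum_{i\text{ heavy}}(\eta_i)_+-\ell\sum_{i\text{ light}}\sum_j(a_{ij}-\bar a_{ij})^2+o(1).
\end{equation}
By \ref{G1}, the second term is at most $3\sqrt{k\ell}$. If $J\geq-2$, then $rk/q\leq4\sqrt{k\ell}+3$. As $r>q^{2/3}$, this forces $k=O(\ell)$. The double sum in \eqref{e.J} is then $O(1)$, and so $\sum_ia_{ii}=O(\sqrt q)$. This gives \ref{G3}.

\step{5: \ref{G4}.}
Suppose in addition that $k\geq1$, and that all imbalances are at most $10^{-3}/\ell$. Then \eqref{e.J} gives $J\leq-0.99$. Given that $\sigma$ and $\tau$ are proper, the edges are independent and uniform on a set containing a proportion at least $1-3/q$ of all pairs. Greediness is an increasing event. We may therefore replace $M$ by a Poisson variable with the same mean, at the cost of a factor $2$. For $i<\sigma_v$, the events that $v$ has no neighbor in $\sigma^{-1}(i)$ are then independent. There are $(1+o(1))nq/2$ of them, and each has probability at least $0.99q^{-2}$. So $\sigma$ is greedy with probability at most $2e^{-0.49n/q}$. The total rate is at most $(1.46-0.99-0.49)/q<0$, which gives \ref{G4}.\qed

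\section{The interpolation bound}\label{a.interp}

In this appendix, we recall the argument of \cite{FL, PT} in the form that we need.

\begin{proposition}\label{p.interp}
For all $q\geq3$, $t>0$, $x\in(0,1]$ and $\nu\in\Pr(\Sur)$, we have $x\Phi(t)\leq\PP_x(t,\nu)$.
\end{proposition}

\begin{proof}
Let $\theta=1-e^{-\beta}$ and $u\in[0,1]$. We define a partition function $Z_u$ on $[q]^n$ using factors of three kinds,
\[
1-\theta\,e_{\sigma_v}\cdot e_{\sigma_{v'}},\qquad1-\theta\,e_{\sigma_v}\cdot\mu,\qquad1-\theta\,\mu\cdot\mu'.
\]
Their numbers are Poisson, with means $utn/2$, $(1-u)tn$ and $utn/2$ respectively. All vertices are independent and uniform. Each vector $\mu$ is drawn from its own survey, and these surveys are independent with law $\nu$. Let $\E'$ be the average over the vectors given everything else, and let $F(u)=n^{-1}\E\log\E'Z_u^x$.

Adding a factor $1-\theta\,a\cdot b$ changes $\log\E'Z_u^x$ by
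\[
\log\widetilde\E\big(1-\theta\la a\cdot b\ra_u\big)^x=-\sum_{l\geq1}\frac1l\Big(\sum_{k\geq1}c_k\theta^k\,\widetilde\E\la a\cdot b\ra_u^k\Big)^l.
\]
Here $\la\cdot\ra_u$ is the Gibbs average, $\widetilde\E$ is $\E'$ tilted by $Z_u^x$, and the $c_k\geq0$ are the Taylor coefficients of $1-(1-z)^x$. Using replicas, each product $\prod_{j\leq l}\widetilde\E\la a\cdot b\ra_u^{k_j}$ is the average of a scalar product of two tensors, one for each end of the factor. This tensor is $\bigotimes_j\bigotimes_{i\leq k_j}e_{\sigma_v^{j,i}}$ for a vertex $v$, and $\bigotimes_j\int\mu^{\otimes k_j}\ud P$ for a survey $P$. Let $\mathbf a$ and $\mathbf b$ be the means of these tensors over $v$ and over $P$. Then $F'(u)$ is a combination with non-positive coefficients of averages of $\mathbf a\cdot\mathbf a-2\,\mathbf a\cdot\mathbf b+\mathbf b\cdot\mathbf b$, and so $F(1)\leq F(0)$.

Let $\psi_{x,\theta}$ and $g_{x,\theta}$ be defined as $\psi_x$ and $g_x$, with $1-\theta\mu_i(c)$ and $1-\theta\mu\cdot\mu'$ in place of $1-\mu_i(c)$ and $1-\mu\cdot\mu'$. The inequality $F(1)\leq F(0)$ reads
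\[
\frac xn\E\log Z_\beta\big(G_n(t)\big)+\frac t2\iint g_{x,\theta}\ud\nu\ud\nu\leq\psi_{x,\theta}(t\nu)+o_n(1),
\]
where the error accounts for loops. We let $n$ and then $\beta$ tend to infinity, and conclude by dominated convergence.
\end{proof}

\end{document}
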